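\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\lab}[1]{\langle #1\rangle}

\begin{document}

\title[Betti numbers and systoles of $3$-manifolds]{Optimal systolic
bounds for the first Betti number of closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every Riemannian metric on a closed aspherical
$3$-manifold with first Betti number $b_1$ satisfies
$$\Vol\geq c\,\frac{b_1}{\log^2(2+b_1)}\,\sys^3 .$$
Moreover, the following bounds hold:
(i) $b_1\leq CV/L$ for every triangulation with $V$ tetrahedra and
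combinatorial systole $L$;
(ii) $b_1\leq C\Vol/\sys$ for every metric with $Ric\geq-2$ and
$\sys\geq1$.
The constants are universal, and all three inequalities are optimal up
to their values. The results extend to all closed orientable
$3$-manifolds once the $S^2\times S^1$ summands are discounted.
\end{abstract}

\maketitle

\section{Introduction}

In his fundamental work \cite{Gr83}, Gromov proved that the volume of a
closed aspherical Riemannian $n$-manifold is at least $c_n\sys^n$, where
the \textit{systole} $\sys$ is the length of a shortest noncontractible
loop. He also found that this inequality improves as the topology
becomes more complicated. This leads to the problem of determining how
fast the \textit{systolic volume}
$$\sigma(M)=\inf_g\frac{\Vol(M,g)}{\sys(M,g)^n}$$
has to grow with the topological invariants of $M$, and with the Betti
numbers in particular, cf. \cite[\S6.4]{Gr83} and \cite[\S3.C]{Gr96}.

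For surfaces the answer is known. In genus $k$ the systolic volume has
order $k/\log^2k$, the lower bound being due to Gromov and the upper
bound to Buser and Sarnak \cite{BS}. For aspherical manifolds of higher
dimension, Gromov obtained the estimates
\begin{equation}\label{e11}
\sigma(M)\geq\frac{c_n\,b}{\exp(C_n\sqrt{\log b})},\qquad
\sigma(M)\geq\frac{c_n\|M\|}{\log^n(2+\|M\|)},
\end{equation}
where $b$ is the sum of the Betti numbers and $\|M\|$ is the simplicial
volume. See \cite{Ch} for an estimate of the first type in terms of the
complexity of a $3$-manifold. A hyperbolic $3$-manifold satisfies
$b_1\leq C\|M\|$ (see for instance \cite{GS}), so the second estimate
gives it a systolic volume of order at least $b_1/\log^3b_1$. For graph
manifolds that estimate is empty. To our knowledge the true order of
growth in dimension three has remained open, even for manifolds of
hyperbolic type.

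This paper determines the optimal order for closed $3$-manifolds. Betti
numbers are taken with real coefficients. For a closed orientable
$3$-manifold $M$, let $\beta(M)$ be $b_1(M)$ minus the number of
$S^2\times S^1$ summands in its prime decomposition. Thus
$\beta(M)=b_1(M)$ when $M$ is aspherical. Our main theorem reads as
follows.

\begin{theorem}\label{t11}
There is a universal constant $c>0$ such that every closed orientable
$3$-manifold $M$ satisfies
$$\sigma(M)\geq c\,\frac{\beta(M)}{\log^2(2+\beta(M))}.$$
The reverse inequality, with another constant, holds for a sequence of
aspherical $3$-manifolds with $b_1\rightarrow\infty$.
\end{theorem}

So the exponent of the logarithm is the same as for surfaces, and is
smaller than the dimension. The summands $S^2\times S^1$ have to be
discounted, since their connected sums have zero systolic volume.

The absence of a third logarithm reflects a combinatorial fact. The
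\textit{combinatorial systole} of a triangulation is the least number of
edges in a noncontractible edge loop.

\begin{theorem}\label{t12}
There is a universal constant $C$ such that, if a closed orientable
$3$-manifold $M$ has a triangulation with $V$ tetrahedra and
combinatorial systole $L$, then
$$\beta(M)\leq C\,\frac{V}{L}.$$
\end{theorem}

No bound on the vertex degrees is assumed. The analogous statement for
surfaces is false, as finite covers of a surface of genus two show. In
dimension three, the results of Lott and L\"uck \cite{LL,Lu} give
$b_1=o(V)$ along an exhausting tower of regular covers of one fixed
aspherical manifold. Theorem \ref{t12} provides the optimal rate, with a
constant that depends neither on the manifold nor on the triangulation.
It has a Riemannian counterpart:

\begin{theorem}\label{t13}
There is a universal constant $C$ such that every closed orientable
Riemannian $3$-manifold $(M,g)$ with $Ric\geq-2g$ and $\sys(M,g)\geq1$
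satisfies
$$\beta(M)\leq C\,\frac{\Vol(M,g)}{\sys(M,g)}.$$
\end{theorem}

For hyperbolic metrics this bound follows from the Price inequalities of
Di Cerbo and Stern \cite{DS}, see also the earlier work of Clair and
Whyte \cite{CW}. Theorem \ref{t13} needs no upper curvature bound and
allows conjugate points.

Theorems \ref{t12} and \ref{t13} are optimal up to the value of $C$, see
Remark \ref{r51}. All three inequalities hold for nonorientable
aspherical manifolds as well, with $b_1$ in place of $\beta$, by passing
to the double cover. Our proof uses harmonic forms and geometrization,
and we make no claim about finite coefficient fields or higher
dimensions.

Let us explain the main difficulty. The given metric is unrelated to the
geometric structures on the pieces of $M$, and its systole does not
bound the injectivity radius of a hyperbolic piece from below. What
survives straightening is a measure on the piece, of controlled total
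mass, which every noncontractible loop has to cross. The new analytic
step is to bound $b_1$ by the mass of any such measure (Theorem
\ref{t31}). For this we use the stress tensor identity behind the Price
inequality \cite{Pr,DS}, with a cutoff function and an inner product
both adapted to the measure. The other tools have known sources.
Straightening is due to Thurston \cite{Th} and Gromov \cite{Gr82}, and
the area of a straightened $2$-complex was used by Cooper \cite{Co}. We
add up the pieces by means of medians in a tree, as in the proof of the
additivity of simplicial volume \cite{Gr82,BBF}. The random partition in
Section 5 is that of Miller, Peng and Xu \cite{MPX}.

Section 2 collects the theorems that we quote and introduces weighted
cycles, called networks. Section 3 contains the estimate for hyperbolic
manifolds, and Section 4 extends it to aspherical ones. Theorems
\ref{t11}, \ref{t12} and \ref{t13} are deduced in Section 5.

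\section{Preliminaries}

Throughout, manifolds are connected, and $c$ and $C$ denote positive
universal constants which may change from line to line.

Let $\Gamma$ be a finitely presented group and
$a\in H_3(\Gamma;\mathbb{Z})$. A \textit{geometric cycle} representing
$a$ is an oriented closed simplicial $3$-pseudomanifold $P$ with a
piecewise smooth Riemannian metric and a map
$f:P\rightarrow K(\Gamma,1)$ such that $f_*[P]=a$. Its systole is the
least length of a loop whose image under $f$ is noncontractible. The
infimum of $\Vol/\sys^3$ over these cycles is denoted by $\sigma(a)$. We
need Gromov's regularization theorem, of which Bulteau gave a complete
proof.

\begin{theorem}[{\cite[\S6.4]{Gr83}, \cite{Bu}}]\label{t21}
There is a universal constant $c>0$ with the following property. For
every $a\neq0$ and $0<\varepsilon<\frac12$ there is a geometric cycle
representing $a$, with systole $1$ and volume at most
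$\sigma(a)+\varepsilon$, in which every ball of radius
$R\in[\varepsilon,\frac12]$ has volume at least $cR^3$.
\end{theorem}

We use geometrization in the form below, cf. \cite[Chapter 1]{AFW}.

\begin{theorem}[\cite{Pe1,Pe2}]\label{t22}
Let $M$ be a closed orientable aspherical $3$-manifold which is not a
flat, Nil or Sol manifold. Then a finite, possibly empty, family of
disjoint incompressible tori cuts $M$ into open pieces of three types:
\begin{itemize}
\item[(H)] complete hyperbolic manifolds of finite volume;
\item[(S)] Seifert manifolds over complete hyperbolic $2$-orbifolds of
finite area;
\item[(K)] twisted interval bundles over the Klein bottle.
\end{itemize}
Each torus has a piece of type {\rm(H)} or {\rm(S)} on at least one side.
\end{theorem}

Now let $\Gamma$ be torsion free and let $Z$ be a nonempty set with a
free $\Gamma$-action. Let $C_*(Z)$ be the oriented chain complex of the
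full simplex on $Z$. Its generators $[z_0,\dots,z_k]$ are alternating,
and vanish when two entries coincide. No nontrivial element of $\Gamma$
preserves a nonempty finite subset of $Z$. Hence $C_*(Z)$ is a free
resolution of $\mathbb{Z}$, and the complex of coinvariants
$C_*(Z)_\Gamma$ computes $H_*(\Gamma;\mathbb{Z})$.

An oriented edge $e$ of a graph runs from $e^-$ to $e^+$, and $\bar e$
is its reverse. A \textit{network} over $\Gamma$ is a graph $G$, not
necessarily connected, on which $\Gamma$ acts freely with finite
quotient, together with the following equivariant data: a label
$\lab{s}=[z_0,z_1,z_2,z_3]$ for each vertex $s$, a label
$\lab{e}=-\lab{\bar e}=[z_0',z_1',z_2']$ for each oriented edge $e$, and
weights $w(e)=w(\bar e)\geq0$. Labels may be zero. We require that
\begin{itemize}
\item[(N1)] $\partial\lab{s}=\sum_{e^-=s}\lab{e}$ for every vertex $s$;
\item[(N2)] every path from a vertex $s$ to $\gamma s$, with
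$\gamma\neq1$, has total weight at least $1$.
\end{itemize}
A sum over the edges of a graph counts each unoriented edge once. By
(N1), $\sum_{s\in G/\Gamma}\lab{s}$ is a cycle in $C_3(Z)_\Gamma$. We
write $[G]\in H_3(\Gamma;\mathbb{Z})$ for its class, and define the
\textit{mass} of $G$ by
$$|G|=\sum_{e\in G/\Gamma,\ \lab{e}\neq0}w(e).$$
Applying an equivariant map $Z\rightarrow Z'$ to the labels preserves
$[G]$ and does not increase $|G|$. So we may choose the free
$\Gamma$-set $Z$ as we like.

The basic example comes from a map $f:P\rightarrow K(\Gamma,1)$ as
above. Let $\widetilde P$ be the induced $\Gamma$-cover, let $G$ be its
dual graph, and let $\lambda$ be an equivariant map from the vertices of
$\widetilde P$ to $Z$. A vertex of $G$ is an oriented tetrahedron. An
oriented edge of $G$ is a triangle, oriented as a face of the
tetrahedron where the edge starts. Label both by their images under
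$\lambda$. Then (N1) holds, and any weights satisfying (N2) make $G$ a
network. Since $\lambda$ induces an equivariant chain map
$C_*(\widetilde P)\rightarrow C_*(Z)$ preserving the augmentation, we
have $[G]=f_*[P]$.

Let $B\subset\Gamma$ be an infinite cyclic subgroup with generator
$\gamma$. Choose a function $H$ on the vertices of $G$ with
$H(\gamma s)=H(s)+1$. The \textit{winding number} of a finite real
$1$-cycle $F$ in $G/B$ is
\begin{equation}\label{e21}
\sum_{e\in G/B}F(e)\big(H(e^+)-H(e^-)\big).
\end{equation}
It is the image of $F$ under the homomorphism
$H_1(G/B;\mathbb{R})\rightarrow B\otimes\mathbb{R}=\mathbb{R}$ defined
by the covering $G\rightarrow G/B$.

\begin{lemma}\label{l21}
Let $G$ be a network.
\begin{itemize}
\item[(a)] The support of a finite cycle in $G/B$ with nonzero winding
number has total weight at least $1$.
\item[(b)] If $[G]\neq0$, then $|G|\geq1$.
\end{itemize}
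\end{lemma}
\begin{proof}
(a) The cycle is a linear combination of simple loops in its support.
One of them has nonzero winding number, and (N2) applies to its lift.

(b) Delete the edges with zero label. If $|G|<1$, then by (N2) all
simple loops in $G/\Gamma$ lift to loops. So each component of
$G/\Gamma$ lifts isomorphically to a component $K$ of $G$. By (N1) the
chain $\sum_{s\in K}\lab{s}$ is a cycle in $C_3(Z)$, hence a boundary.
Thus $[G]=0$.
\end{proof}

\section{Harmonic forms on hyperbolic 3-manifolds of finite volume}

In this section $N=\HH^3/\Lambda$ is a complete orientable hyperbolic
manifold of finite volume, compact or not. We prove the following
estimate.

\begin{theorem}\label{t31}
Let $\mu$ be a locally finite $\Lambda$-invariant Borel measure on
$\HH^3$, and let $W$ be the total mass of the induced measure on $N$.
Suppose that
\begin{equation}\label{e31}
\sum_{i=0}^{k-1}\mu\big(B(x_i,2)\big)\geq1
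\end{equation}
whenever $k\geq2$, $d(x_i,x_{i+1})\leq1$ for all $i<k$, and
$x_k=\gamma x_0$ for some $\gamma\in\Lambda\setminus\{1\}$. Then
$b_1(N)\leq CW$.
\end{theorem}

Three lemmas are needed. The first is a form of the Price inequality
with an arbitrary cutoff function.

\begin{lemma}\label{l31}
Let $\alpha$ be a closed and coclosed $1$-form on an open set
$U\subset\HH^3$, and let $\phi\geq0$ be a Lipschitz function with
compact support in $U$. If $t$ is the distance from a point of $\HH^3$,
then
$$\int_U\frac{\phi\,|\alpha|^2}{\cosh^2t}\,dv\leq
\int_U|\nabla\phi|\,|\alpha|^2dv.$$
\end{lemma}
\begin{proof}
The tensor $T=\frac12|\alpha|^2g-\alpha\otimes\alpha$ is divergence
free, because $\nabla\alpha$ is symmetric and trace free. Its trace and
its operator norm are both $\frac12|\alpha|^2$. The smooth function
$\psi=\log\cosh t$ has $|\nabla\psi|\leq1$ and
$\nabla^2\psi=g-\tanh^2t\,dt^2$. Therefore
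$$\operatorname{div}\big(T(\nabla\psi,\cdot)\big)=
\langle T,\nabla^2\psi\rangle=
\frac{|\alpha|^2}{2\cosh^2t}+\tanh^2t\;\alpha(\partial_t)^2.$$
Multiply by $\phi$, integrate by parts, and use
$|T(\nabla\psi,\nabla\phi)|\leq\frac12|\nabla\phi||\alpha|^2$.
\end{proof}

Next we remove the deep thin part of $N$.

\begin{lemma}\label{l32}
There are a universal constant $r_0\in(0,\frac14)$ and a compact domain
$N_0\subset N$ with the following properties:
\begin{itemize}
\item[(i)] its preimage $\widetilde N_0\subset\HH^3$ is the complement
of a family of horoballs and of tubes of radius at least $1$ about
geodesics, at mutual distance at least $2$;
\item[(ii)] the injectivity radius of $N$ is at least $r_0$ on $N_0$ and
at most $1$ on $\partial N_0$;
\item[(iii)] $b_1(N)\leq b_1(N_0)$.
\end{itemize}
\end{lemma}
\begin{proof}
By the Margulis lemma there is a universal $\varepsilon_0\leq1$ for
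which $\{\inj<\varepsilon_0\}$ is a finite disjoint union of
horospherical cusps and round tubes about closed geodesics, cf.
\cite{Th}. From each cusp, and from each tube of radius at least $2$,
remove the points at distance more than $1$ from its boundary. Call the
rest $N_0$. Then (i) and the upper bound in (ii) are clear, and (iii)
holds because $\pi_1(N_0)\rightarrow\pi_1(N)$ is onto.

The radius of a tube tends to infinity as the length of its core tends
to zero \cite{Me}. So the injectivity radius has a universal lower bound
on tubes of radius less than $2$. An isometry with translation length
$l$ and rotation angle $\vartheta$ moves a point at distance $t$ from
its axis by the distance $D$ given by
$$\sinh^2(D/2)=\sinh^2(l/2)\cosh^2t+\sin^2(\vartheta/2)\sinh^2t.$$
When $t\geq2$ is decreased by at most $1$, the right side drops by a
bounded factor. In a cusp, $\sinh(D/2)$ drops by a factor $e$ per unit
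of depth. This gives the lower bound in (ii).
\end{proof}

We now replace $\mu$ by a bounded density. Fix a continuous function
$\kappa:[0,\infty)\rightarrow[0,1]$ which is $1$ on $[0,6]$ and $0$ on
$[7,\infty)$. For $0<\eta<1$ put
$$u(x)=2\int_{\HH^3}\kappa\big(d(x,y)\big)\,d\mu(y),\qquad
\rho=\max\{\eta,\min\{1,u\}\}.$$
These functions are continuous and $\Lambda$-invariant. Unfolding the
integral gives $\int_Nu\,dv\leq2\Vol(B_7)W$, where $B_7\subset\HH^3$ is
a ball of radius $7$. Hence
\begin{equation}\label{e32}
\int_N\rho\,dv\leq CW+\eta\Vol(N).
\end{equation}
The \textit{$\rho$-length} of a path is the integral of $\rho$ along it.

\begin{lemma}\label{l33}
We have $\rho=1$ within distance $3$ of every point where $\inj\leq1$.
Every path in $\widetilde N_0$ from a point $x$ to $\gamma x$, with
$\gamma\neq1$, has $\rho$-length at least $2r_0$.
\end{lemma}
\begin{proof}
If $\inj(x)\leq1$, then $d(x,\gamma x)\leq2$ for some $\gamma\neq1$.
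Applying (\ref{e31}) to $x$, the midpoint and $\gamma x$, we get
$2\mu(B(x,3))\geq1$. So $u\geq1$ within distance $3$ of $x$.

Consider a path in $\widetilde N_0$ from $x$ to $\gamma x$. Its length
is at least $2r_0$. If it is at most $2$, then $\rho=1$ along the path
by the first assertion. Otherwise divide the path into $k\geq2$ arcs of
length between $\frac12$ and $1$, with initial points
$x_0,\dots,x_{k-1}$. On the arc starting at $x_i$ we have
$\rho\geq\min\{1,\mu(B(x_i,2))\}$. By (\ref{e31}) these minima add up to
at least $1$, so the $\rho$-length is at least $\frac12\geq2r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t31}]
Let $\mathcal{H}$ be the space of closed and coclosed $1$-forms on $N_0$
whose normal component vanishes on $\partial N_0$. By Hodge theory
\cite{Sc}, $\dim\mathcal{H}=b_1(N_0)$. We use the same letter for a form
and its lift. The local elliptic estimate for the Hodge Laplacian with
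absolute boundary conditions gives
\begin{equation}\label{e33}
|\alpha(x)|^2\leq C\int_{B(x,r_0/2)\cap\widetilde N_0}|\alpha|^2dv,
\qquad\alpha\in\mathcal{H},\ x\in\widetilde N_0.
\end{equation}
The constant is universal by Lemma \ref{l32}(i). Indeed, the ball meets
at most one boundary component, and the tubes of radius at least $1$
together with the horoballs form, locally and up to isometry, a compact
family of smooth domains.

\begin{claim}\label{c31}
For all $\alpha\in\mathcal{H}$ and $x\in\widetilde N_0$,
$$|\alpha(x)|^2\leq C\int_{N_0}\rho\,|\alpha|^2dv.$$
\end{claim}
\begin{proof}[Proof of the Claim]
The ball $B(x,r_0/2)$ embeds in $N$. If $x$ is within distance $1$ of
$\partial\widetilde N_0$, then $\rho=1$ on this ball and (\ref{e33})
suffices.

Otherwise, let $d_\rho$ be the distance defined by the $\rho$-length of
paths in $\widetilde N_0$, and set
$$\phi(y)=\max\{0,\,r_0-d_\rho(x,y)\}.$$
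A path from $x$ to the boundary has $\rho$-length at least $1$, and
$\rho\geq\eta$. So $\phi$ has compact support in the interior of
$\widetilde N_0$. We have $|\nabla\phi|\leq\rho$ almost everywhere, and
$\phi\geq r_0/2$ on $B(x,r_0/2)$ since $\rho\leq1$. Two points of
$\{\phi>0\}$ are at $d_\rho$-distance less than $2r_0$, so this set
embeds in $N_0$ by Lemma \ref{l33}. Now (\ref{e33}) and Lemma \ref{l31},
with $t=d(x,\cdot)$, yield
$$|\alpha(x)|^2\leq C\int\frac{\phi|\alpha|^2}{\cosh^2t}\,dv
\leq C\int_{\{\phi>0\}}\rho|\alpha|^2dv
\leq C\int_{N_0}\rho|\alpha|^2dv.$$
This is the claim.
\end{proof}

Let $\{\alpha_i\}$ be a basis of $\mathcal{H}$ which is orthonormal for
the inner product $\int_{N_0}\rho\langle\cdot,\cdot\rangle dv$. For a
unit tangent vector $v$, the sum $\sum_i\alpha_i(v)^2$ is the squared
norm of the functional $\alpha\mapsto\alpha(v)$. By Claim \ref{c31} it
is at most $C$. Summing over an orthonormal frame and integrating, we
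obtain
$$b_1(N)\leq\dim\mathcal{H}=\int_{N_0}\rho\sum_i|\alpha_i|^2dv
\leq C\int_N\rho\,dv.$$
Now use (\ref{e32}) and let $\eta\rightarrow0$.
\end{proof}

\section{Networks on aspherical 3-manifolds}

Here $M$ is a closed oriented aspherical $3$-manifold. Its fundamental
group $\Gamma$ is torsion free. The goal of the section is

\begin{theorem}\label{t41}
If $G$ is a network over $\Gamma$ with $[G]=[M]$, then
$b_1(M)\leq C|G|$.
\end{theorem}

Flat, Nil and Sol manifolds have $b_1\leq3$, so Lemma \ref{l21}(b)
settles these cases. From now on we assume that $M$ is decomposed as in
Theorem \ref{t22}, and we take the labels of $G$ in the universal cover,
$Z=\widetilde M$.

Let $N$ be a piece of type (H) or (S). Fix a component $\widetilde N$ of
its preimage in $\widetilde M$, with stabilizer $\Lambda\cong\pi_1(N)$.
In type (H), put $m=3$ and let $\Phi:\widetilde N\rightarrow\HH^3$ be
the developing map. In type (S), put $m=2$ and let
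$\Phi:\widetilde N\rightarrow\HH^2$ be the projection to the universal
cover of the base orbifold. In both cases $\Phi$ is equivariant for an
isometric action of $\Lambda$ on $\HH^m$. If $A$ is the kernel of this
action, then $\Lambda/A$ is a lattice. In type (H), $A$ is trivial. In
type (S), $A$ is the infinite cyclic group generated by a regular fibre,
and $\widetilde N/A\rightarrow\HH^2$ is a circle bundle.

Each component of $\widetilde M\setminus\widetilde N$ is bounded by one
plane, which corresponds to a parabolic fixed point of $\Lambda/A$. We
send the whole component to that point. This extends $\Phi$ to a
$\Lambda$-equivariant map
$$\Phi:\widetilde M\rightarrow\HH^m\cup\partial\HH^m.$$
For a simplex $\tau=[z_0,\dots,z_k]$, let $\Delta\tau$ be the oriented
affine simplex with vertices $\Phi(z_0),\dots,\Phi(z_k)$ in the Klein
model. It is a geodesic simplex, possibly degenerate and possibly with
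ideal vertices.

\begin{lemma}\label{l41}
{\rm(a)} Let $\tau$ be a $2$-simplex. Among all pairs consisting of a
piece $N$ of type {\rm(H)} or {\rm(S)} and a coset
$\Lambda\gamma\subset\Gamma$, there is at most one for which $\Phi$
takes three distinct values on the vertices of $\gamma\tau$.

{\rm(b)} Fix $N$, a simplex $\tau$ of any dimension and a compact set
$K\subset\HH^m$. There are only finitely many cosets $A\gamma$ such that
$\Delta(\gamma\tau)$ has at least three distinct vertices and meets $K$.
\end{lemma}
\begin{proof}
(a) Consider the tree dual to the lifts of the tori. Send each lifted
piece to its vertex, and each plane to the midpoint of its edge. If
$\Phi$ takes three values on $\gamma\tau$, then no two vertices of
$\tau$ lie in the same component of
$\widetilde M\setminus\gamma^{-1}\widetilde N$. So the vertex
$\gamma^{-1}\widetilde N$ is the median of their images in the tree.
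This determines $N$ and $\Lambda\gamma$.

(b) By (a), only finitely many cosets $\Lambda\gamma$ can occur. Choose
a $\Lambda$-invariant family of horoballs, one at each parabolic point,
all missing $K$. The part of $\Delta(\gamma\tau)\cap\HH^m$ outside these
horoballs is bounded. As $\Lambda/A$ acts properly, only finitely many
of its translates meet $K$.
\end{proof}

For each piece $N$ define a measure on $\HH^m$ by
$$\mu_N(E)=\sum_{e\in G/A}w(e)\Area\big(E\cap\Delta\lab{e}\big),$$
where zero labels contribute nothing. It is $\Lambda$-invariant, and
locally finite by Lemma \ref{l41}(b). Its total mass on $\HH^m/\Lambda$
is $W_N=\sum_{e\in G/\Lambda}w(e)\Area(\Delta\lab{e})$. A geodesic
triangle has area at most $\pi$, so Lemma \ref{l41}(a) gives
\begin{equation}\label{e41}
\sum_NW_N\leq\pi|G|.
\end{equation}

Orient $\HH^m$. For an $m$-simplex $\tau$ and $y\in\HH^m$, let
$c_y(\tau)$ be the orientation sign of $\Delta\tau$ if this simplex is
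nondegenerate and contains $y$ in its interior, and let $c_y(\tau)=0$
otherwise. The hypothesis $[G]=[M]$ enters through the following key
lemma.

\begin{lemma}\label{l42}
For almost every $y\in\HH^m$ the following holds.
\begin{itemize}
\item[(H)] If $m=3$, then $\sum_{s\in G}c_y\lab{s}=\pm1$.
\item[(S)] If $m=2$, then $e\mapsto c_y\lab{e}$ is a finite cycle in
$G/A$ with winding number $\pm1$.
\end{itemize}
\end{lemma}

We first draw the consequences and return to its proof afterwards.

\begin{lemma}\label{l43}
If $N$ is of type {\rm(S)}, then $b_1(N)\leq CW_N$.
\end{lemma}
\begin{proof}
By Lemmas \ref{l42} and \ref{l21}(a), the density of $\mu_N$ with
respect to area is at least $1$ almost everywhere. Hence
$W_N\geq2\pi|\chi(O)|$, where $O$ is the base orbifold. Let $\Sigma$ be
the underlying surface of $O$. Then $\chi(O)\leq\chi(\Sigma)$, and so
$$b_1(N)\leq1+b_1(\Sigma)\leq3-\chi(\Sigma)\leq3+|\chi(O)|.$$
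Every hyperbolic $2$-orbifold has $|\chi(O)|\geq\frac1{84}$, and the
lemma follows.
\end{proof}

\begin{lemma}\label{l44}
If $N$ is of type {\rm(H)}, then $b_1(N)\leq CW_N$.
\end{lemma}
\begin{proof}
Call a piecewise geodesic path in $\HH^3$ \textit{generic} if its
initial point satisfies Lemma \ref{l42}, if it misses the sides of all
triangles $\Delta\lab{e}$, and if its corners and endpoints lie off the
planes of the nondegenerate ones.

\begin{claim}\label{c41}
A generic path $p$ from $y$ to $\gamma y$, with
$\gamma\in\Lambda\setminus\{1\}$, satisfies
$$\sum_{e\in G}w(e)\,\#\big(p\cap\Delta\lab{e}\big)\geq1.$$
\end{claim}
\begin{proof}[Proof of the Claim]
Let $F(e)$ be the algebraic intersection number of $p$ with
$\Delta\lab{e}$. By Lemma \ref{l41}(b), $F$ is a finite $1$-chain in
$G$. By (N1), with a suitable sign convention,
$$\sum_{e^-=s}F(e)=c_y\lab{s}-c_{\gamma y}\lab{s}
=c_y\lab{s}-c_y\lab{\gamma^{-1}s}.$$
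So $F$ projects to a cycle in $G/B$, where $B$ is generated by $\gamma$.
Summation by parts in (\ref{e21}) shows that its winding number is
$$-\sum_{s\in G}H(s)\big(c_y\lab{s}-c_y\lab{\gamma^{-1}s}\big)
=\sum_{s\in G}c_y\lab{s}=\pm1.$$
By Lemma \ref{l21}(a) its support has weight at least $1$. Every edge of
this support has a lift $e$ for which $p$ meets $\Delta\lab{e}$.
\end{proof}

Let $x_0,\dots,x_k=\gamma x_0$ be as in Theorem \ref{t31}. Choose
$y_i\in B(x_i,1)$ uniformly and independently for $0\leq i<k$, and put
$y_k=\gamma y_0$. The piecewise geodesic path through $y_0,\dots,y_k$ is
almost surely generic. Since $k\geq2$, the endpoints of each segment
$[y_i,y_{i+1}]$ are independent. This segment lies in $B(x_i,2)$, and
it meets a given geodesic triangle $\Delta$ with probability at most
$C\Area(\Delta\cap B(x_i,2))$. To see this, use the Klein model centred
at $x_i$, where the hyperbolic and Euclidean metrics are uniformly
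comparable on $B(x_i,2)$. The law of the line through $y_i$ and
$y_{i+1}$ has bounded density with respect to the invariant measure on
Euclidean lines, so Crofton's formula applies.

Taking expectations in Claim \ref{c41}, we find
$$1\leq C\sum_{i=0}^{k-1}\mu_N\big(B(x_i,2)\big).$$
Thus $C\mu_N$ satisfies (\ref{e31}), and Theorem \ref{t31} gives the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t41}]
Let $q$ be the number of tori, and let $b$ be the sum of $b_1(N)$ over
the pieces of type (H) and (S). A compact orientable $3$-manifold
bounded by $j$ tori has $b_1\geq j$. Every torus is adjacent to such a
piece, so $q\leq b$. There are at most $q$ pieces of type (K), each with
$b_1=1$. The Mayer--Vietoris sequence therefore gives
$$b_1(M)\leq q+(b+q)\leq3b.$$
By Lemmas \ref{l43} and \ref{l44} and by (\ref{e41}), $b\leq C|G|$.
\end{proof}

It remains to prove the key lemma.

\begin{proof}[Proof of Lemma \ref{l42}]
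Let $\omega$ be a smooth $m$-form with compact support in $\HH^m$, and
put
$$c_\omega(\tau)=\int_{\Delta\tau}\omega
=\int_{\HH^m}c_y(\tau)\,\omega(y).$$
By Stokes' theorem in the Klein model, $c_\omega$ is a cocycle on
$C_*(\widetilde M)$. It is $A$-invariant. If $m=3$, let
$D_\omega(G)=\sum_{s\in G}c_\omega\lab{s}$. If $m=2$, then
$e\mapsto c_\omega\lab{e}$ is a cycle in $G/A$ by (N1), and we let
$D_\omega(G)$ be its winding number. The sums involved are finite by
Lemma \ref{l41}(b). Define $D_y(G)$ in the same way from $c_y$. When
$m=2$, this makes sense for all $y$ off the countably many sides of the
triangles $\Delta\lab{e}$, since $c_y(\partial\lab{s})=0$ for such $y$.
The function $y\mapsto D_y(G)$ is locally bounded, and
$D_\omega(G)=\int D_y(G)\,\omega(y)$. So it is enough to prove
\begin{equation}\label{e42}
D_\omega(G)=\pm\int_{\HH^m}\omega,
\end{equation}
with a sign independent of $\omega$.

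\begin{claim}\label{c42}
$D_\omega(G)$ depends only on $\omega$ and the class $[G]$.
\end{claim}
\begin{proof}[Proof of the Claim]
We first write
\begin{equation}\label{e43}
D_\omega(G)=\sum_{s\in G/A}\Omega\lab{s}
\end{equation}
for an $A$-invariant $3$-cocycle $\Omega$ independent of $G$. If $m=3$,
take $\Omega=c_\omega$. If $m=2$, let $a$ generate $A$, and choose
$h:\widetilde M\rightarrow\mathbb{R}$ with $h(az)=h(z)+1$. Let
$\bar h(\tau)$ be the mean of $h$ over the vertices of a $2$-simplex
$\tau$, and let $\Omega$ be the coboundary of the cochain
$\tau\mapsto\bar h(\tau)c_\omega(\tau)$. It is $A$-invariant because
$c_\omega$ is an $A$-invariant cocycle. By (N1),
$$\Omega\lab{s}=\sum_{e^-=s}\big(\bar h\lab{e}-H(s)\big)c_\omega\lab{e}.$$
On summing over $s\in G/A$, the two orientations of an edge together
contribute $(H(e^+)-H(e^-))c_\omega\lab{e}$. This gives (\ref{e43}).

In both cases the sum
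$\widehat\Omega(\tau)=\sum_{A\gamma}\Omega(\gamma\tau)$ over the cosets
of $A$ in $\Gamma$ is finite, by Lemma \ref{l41}(b). It defines a
$\Gamma$-invariant cocycle, and (\ref{e43}) says that $D_\omega(G)$ is
the value of $\widehat\Omega$ on $[G]$.
\end{proof}

We may thus assume that $G$ is the dual graph of the lift to
$\widetilde M$ of a smooth triangulation of $M$, with $\lambda$ the
inclusion of the vertex set. Choose a $\Lambda$-invariant family of
disjoint horoballs at the parabolic points, missing the support of
$\omega$, and add to each horoball its centre. Take the triangulation so
fine that each simplex either lies in $\widetilde N$ or is mapped by
$\Phi$ into a single horoball. This is possible because the preimage of
a horoball contains a uniform neighbourhood of the corresponding
component of $\widetilde M\setminus\widetilde N$.

The form $\Phi^*\omega$, extended by zero, is a smooth closed form with
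compact support on $\widetilde M/A$. For an $(m-1)$-simplex
$\tau\subset\widetilde N$, let $\zeta(\tau)$ be the integral of $\omega$
over the linear homotopy from $\Phi|_\tau$ to $\Delta\tau$ in the Klein
model. Put $\zeta=0$ on the other $(m-1)$-simplices. With suitable
orientations of the homotopies, every $m$-simplex $\tau$ of the
triangulation satisfies
$$c_\omega(\tau)-\int_\tau\Phi^*\omega=\zeta(\partial\tau).$$
For $\tau\subset\widetilde N$ this is Stokes' theorem. For the other
simplices all terms vanish, since horoballs are convex. The simplices
not mapped into a single horoball form finitely many $\Lambda$-orbits,
and their homotopies have compact image in $\HH^m$. Hence $\zeta$ has
finite support modulo $A$.

It follows that $c_\omega$ represents the class of $\Phi^*\omega$ in
$H^m_c(\widetilde M/A;\mathbb{R})$. If $m=3$, then
$D_\omega(G)=\int_{\widetilde M}\Phi^*\omega=\pm\int\omega$. If $m=2$,
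the cycle $e\mapsto c_\omega\lab{e}$ is Poincar\'e dual to this class.
So it is homologous in $\widetilde M/A$ to $\pm\int\omega$ times a fibre
of the circle bundle $\widetilde N/A\rightarrow\HH^2$. The fibre
represents a generator of $A$. This proves (\ref{e42}) in both cases.
\end{proof}

\section{Systolic inequalities on closed 3-manifolds}

Let $M$ be any closed oriented $3$-manifold, and let $M_1,\dots,M_k$ be
its aspherical prime summands. Every other summand is $S^2\times S^1$ or
has finite fundamental group, so $\beta(M)=\sum_ib_1(M_i)$. We may
assume $k\geq1$. Put $\Gamma_i=\pi_1(M_i)$ and
$\Gamma=\Gamma_1*\dots*\Gamma_k$, a torsion free group. Collapsing the
connecting spheres and the other summands gives a map
$$f:M\rightarrow M_1\vee\dots\vee M_k=K(\Gamma,1),\qquad
a:=f_*[M]=\sum_i[M_i]\neq0.$$
A loop whose image under $f$ is noncontractible is itself
noncontractible. Hence $\sigma(a)\leq\sigma(M)$.

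\begin{lemma}\label{l51}
Every network $G$ over $\Gamma$ with $[G]=a$ satisfies
$\beta(M)\leq C|G|$.
\end{lemma}
\begin{proof}
Take the labels in $Z=\Gamma$. Let $\pi_i:\Gamma\rightarrow\Gamma_i$
send a reduced word to its first letter if this letter lies in
$\Gamma_i$, and to $1$ otherwise. This map is $\Gamma_i$-equivariant.
Consider the tree whose vertices are the elements $\gamma\in\Gamma$ and
the cosets $\gamma\Gamma_i$, with $\gamma$ joined to each
$\gamma\Gamma_i$. Then $\pi_i(\gamma)$ is the neighbour of the vertex
$\Gamma_i$ in the direction of $\gamma$. So for a $2$-simplex $\tau$, we
can have $\pi_i(\gamma\tau)\neq0$ only if $\gamma^{-1}\Gamma_i$ is the
median of the vertices of $\tau$. This happens for at most one pair
$(i,\Gamma_i\gamma)$.

Let $G_i\subset G$ consist of the edges with $\pi_i\lab{e}\neq0$ and
their endpoints. Keep the weights and apply $\pi_i$ to the labels. By
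the preceding paragraph $G_i$ is a network over $\Gamma_i$, and
$\sum_i|G_i|\leq|G|$. A vertex $s\notin G_i$ has
$\partial\pi_i\lab{s}=0$, hence $\pi_i\lab{s}=0$. Thus $[G_i]$ is the
image of $[G]$ under the map
$$C_j(\Gamma)_\Gamma\rightarrow C_j(\Gamma_i)_{\Gamma_i},\qquad
\tau\mapsto\sum_{\Gamma_i\gamma}\pi_i(\gamma\tau).$$
For $j\geq2$ the sum is finite, and these maps commute with the boundary
operators between such degrees. On simplices with vertices in $\Gamma_l$
the map is the identity if $l=i$ and zero otherwise, because the only
possible median is the vertex $\Gamma_l$. Therefore $[G_i]=[M_i]$. Apply
Theorem \ref{t41} to each $G_i$ and add.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t12}]
Use the basic example of Section 2 with $P=M$, any equivariant map
$\lambda$, and $w=1/L$. A closed dual path crossing $j$ triangles is
homotopic to an edge loop with at most $j$ edges: choose a vertex of
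each triangle, and note that consecutive choices lie in a common
tetrahedron. So (N2) holds. There are $2V$ triangles, hence
$|G|\leq2V/L$, and Lemma \ref{l51} applies.
\end{proof}

For a Riemannian metric we use a very fine triangulation, and choose
$\lambda$ so that nearly all triangles have zero label.

\begin{lemma}\label{l52}
Let $P$ be a geometric cycle representing $a$, with systole at least
$\ell$, and let $0<r\leq\ell/10$. Let $\{p_i\}\subset P$ be a finite set
such that every point is within distance $r$ of it, and every closed
ball of radius $3r$ contains at most $n$ of its points. Then there is a
network $G$ with $[G]=a$ and
$$|G|\leq C\,\frac{\Vol(P)\log^2(2n)}{r^2\ell}.$$
\end{lemma}
\begin{proof}
For all small $\delta>0$, $P$ has a subdivision with at most
$C\delta^{-3}\Vol(P)$ simplices, each of intrinsic diameter at most
$\delta$. To construct it, first subdivide so that on each tetrahedron
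the metric is $2$-bi-Lipschitz to a constant metric. Cut each
tetrahedron by a cubical grid of side $\delta/4$ for that constant
metric. On the shared triangles and edges take the common refinement of
the induced decompositions. Then triangulate the cells by coning from
interior points, in order of dimension. An interior cube yields $48$
tetrahedra. The other cells yield $O(\delta^{-2})$ simplices in total,
with a constant depending on $P$, which is negligible for small
$\delta$.

Fix such a subdivision with $\delta\leq r$. Let $G$ be the dual graph of
$\widetilde P$, with $w=2\delta/\ell$. A dual edge is realized by a path
of length at most $2\delta$, so (N2) holds.

Put $\theta=r^{-1}\log(2n)$. Let $\xi_i$ be independent exponential
random variables of rate $\theta$, each conditioned to be at most $r$.
For a vertex $x$ of $P$, let $i(x)$ be the almost surely unique index
minimizing
$$t_i(x)=d(x,p_i)-\xi_i.$$
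The minimum is at most $r$, so $d(x,p_{i(x)})\leq2r$. Let $Z$ be the
preimage of $\{p_i\}$ in $\widetilde P$. Distinct lifts of a point are
at distance at least $10r$. So for each lift $\tilde x$ of $x$ there is
a unique lift $\lambda(\tilde x)\in Z$ of $p_{i(x)}$ within distance
$2r$ of $\tilde x$. The map $\lambda$ is equivariant, and adjacent
vertices with the same index have the same image. We obtain a network
with $[G]=a$.

Suppose that a triangle with a vertex $x$ has nonzero label. Then its
vertices have three distinct indices $i$. Each of them satisfies
$d(x,p_i)\leq3r$ and $t_i(x)\leq t_{i(x)}(x)+2\delta$. Hence the
following event $E_x$ occurs: among the at most $n$ numbers $t_i(x)$
with $d(x,p_i)\leq3r$, the third smallest exceeds the smallest by at
most $2\delta$.

We estimate the probability of $E_x$ first for unconditioned exponential
variables. Fix the third smallest value $t$, its index, and the two
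indices $i,j$ with smaller values. Given these data, $t-t_i(x)$ and
$t-t_j(x)$ are independent. By lack of memory, each is an exponential
variable of rate $\theta$ plus a nonnegative constant. So $E_x$ has
probability at most $(2\theta\delta)^2$. The at most $n$ relevant
variables are all at most $r$ with probability at least
$(1-\frac1{2n})^n\geq\frac12$. After conditioning, the probability of
$E_x$ is therefore at most $8\theta^2\delta^2$.

The expected mass is thus at most
$$C\delta^{-3}\Vol(P)\cdot8\theta^2\delta^2\cdot\frac{2\delta}{\ell}
\leq C\,\frac{\theta^2\Vol(P)}{\ell},$$
and some outcome gives the required network.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t11}]
Let $g$ be any metric on $M$ and put $S=\Vol(M,g)/\sys(M,g)^3$. Apply
Theorem \ref{t21} with $\varepsilon=\min\{\frac1{20},S\}$. It gives a
cycle $P$ representing $a$, with systole $1$ and volume at most $2S$.
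Let $\{p_i\}$ be a maximal $\frac1{10}$-separated subset of $P$. The
open balls of radius $\frac1{20}$ about its points are disjoint and have
volume at least $c$, so there are at most $CS$ points. Lemma \ref{l52},
with $\ell=1$ and $r=\frac1{10}$, and Lemma \ref{l51} give
$$\beta(M)\leq CS\log^2(2+S).$$
If $S\leq\beta(M)$, we may replace $S$ by $\beta(M)$ inside the
logarithm and get the asserted lower bound for $S$. If $S>\beta(M)$,
that bound is trivial. Now take the infimum over $g$.

For the reverse inequality, take closed orientable hyperbolic surfaces
$\Sigma$ of arbitrarily large genus $q$ and systole $\ell\geq c\log q$,
as provided by \cite{BS}. The product of $\Sigma$ with a circle of
length $\ell$ is aspherical. It has systole $\ell$, volume
$4\pi(q-1)\ell$ and $b_1=2q+1$. Hence its systolic volume is at most
$Cb_1/\log^2(2+b_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t13}]
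Take $P=M$, $\ell=\sys(M,g)$ and $r=\frac1{10}$, and let $\{p_i\}$ be a
maximal $r$-separated set. By the Bishop--Gromov inequality, the
hypothesis of Lemma \ref{l52} holds with a universal $n$. The theorem
follows from Lemmas \ref{l52} and \ref{l51}.
\end{proof}

\begin{remark}\label{r51}
The products $\Sigma\times S^1$ above have $Ric\geq-g$, arbitrarily
large systole and $b_1\geq c\Vol/\sys$. So Theorem \ref{t13} is optimal.
For Theorem \ref{t12}, fix a triangulated surface of genus two and an
integer $L\geq3$. By residual finiteness the surface has a finite cover
$\Sigma$ with combinatorial systole at least $L$. If $\Sigma$ has genus
$q$, then it has at most $Cq$ triangles. Triangulate the product of
$\Sigma$ with a circle of $L$ edges without adding vertices. The result
has combinatorial systole $L$, at most $CqL$ tetrahedra, and $b_1=2q+1$.
\end{remark}

\end{document}
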